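\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\def\ZZ{\mathbf{Z}}
\def\PP{\mathbb{P}}
\def\CA{\mathcal{A}}
\def\CD{\mathcal{D}}
\def\CY{\mathcal{Y}}
\def\ff{\mathfrak{f}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Szpiro's Inequality for Abelian Varieties in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
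We prove Szpiro's inequality, up to isogeny, for all abelian varieties over global function fields. Every isogeny class has a member whose stable height is bounded linearly by the conductor and the genus of the base, with an explicit constant depending only on the dimension and the characteristic. For abelian surfaces the constant is $2$ in every characteristic. We deduce linear bounds for the number of fibres at which the Newton polygon jumps.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective, geometrically connected curve of genus $\gamma$ over a field $k$, and let $A$ be an abelian variety of dimension $g$ over $K=k(X)$. Write $h(A)$ for the stable Faltings height of $A$ and $\ff_A$ for its conductor, and put
$$\chi(A)=\max(0,\ 2\gamma-2+\deg\ff_A).$$
In characteristic zero the height is controlled by the conductor. Following work of Arakelov \cite{Ar} and Faltings \cite{Fa}, Deligne \cite{De} proved that $h(A)\le\frac g2\chi(A)$. The number field analogue of such a linear bound is the generalized Szpiro conjecture.

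In characteristic $p$ the inequality fails as it stands, because a Frobenius twist multiplies the height by $p$ and leaves the conductor unchanged. Szpiro showed that Frobenius twisting is the only obstruction for elliptic curves \cite{Sz90,PS}. He also proved a bound for semistable families of curves, in terms of the number of singular fibres of the family \cite{Sz81}. For abelian varieties it is not enough to undo Frobenius. Moret-Bailly \cite{MB81} found abelian surfaces over $\PP^1$ with positive height and no bad fibres, and the height can be arbitrarily large even when the Kodaira--Spencer map is nonzero (Example \ref{needisogeny}). In all of these examples the excess height is caused by an isogeny. The question that remains is whether every isogeny class contains a member that satisfies a linear bound. We show that it does, with no hypothesis on the polarization, endomorphisms, reduction, Newton polygon or Kodaira--Spencer map.

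From now on $k$ is a finite field of characteristic $p$.

\begin{theorem*}[\ref{main}]
Every abelian variety $A$ of dimension $g$ over $K$ admits a $K$-isogeny $A\to B$ of $p$-power degree such that
$$h(B)\le c(p,g)\,\chi(A),\qquad
c(p,g)=\begin{cases}\frac12(1+p+\dots+p^{g-1}) & p \text{ odd},\\[2pt] 3\cdot 2^{g-2}-1 & p=2.\end{cases}$$
If $g=2$, then $h(B)\le 2\chi(A)$ for every $p$.
\end{theorem*}

For odd $p$ this is Deligne's inequality with $g$ replaced by its $p$-analogue. The constant is best possible for $g=1$ (Example \ref{modular}). We do not determine the best constant for larger $g$, nor whether it must depend on $p$ when $g\ge3$.

Since the Newton polygons of the reductions are isogeny invariants, we obtain statements about $A$ itself.

\begin{corollary*}[\ref{ordinary}]
If $A$ is ordinary, its places of good non-ordinary reduction have total degree at most $(p-1)c(p,g)\chi(A)$. For odd $p$ this is $\frac12(p^g-1)\chi(A)$.
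\end{corollary*}

\begin{corollary*}[\ref{newton}]
For any $A$, the places of good reduction at which the Newton polygon differs from the generic one have total degree at most $C(p,g)(1+\chi(A))$, where $C(p,g)$ depends only on $p$ and $g$.
\end{corollary*}

When the Kodaira--Spencer map of a semistable $A$ has rank $g$, Deligne's inequality follows by taking its determinant. Hindry and Pacheco \cite{HP} consider inequalities of Szpiro type, under hypotheses on this map, in their work on the Brauer--Siegel ratio. For abelian varieties of $\mathrm{GL}_2$-type, height bounds obtained by undoing partial Frobenius twists appear in \cite{KP,Lam}. We know of no earlier linear bound for arbitrary abelian varieties.

Our method has two close relatives. R\"ossler \cite{Ro} and Yuan \cite{Yu} lower the height by dividing by infinitesimal subgroups taken from the Harder--Narasimhan filtration of the Lie algebra, and so obtain positivity of the Hodge bundle. Kedlaya \cite{Ke} bounds the slopes of lattices in general $F$-isocrystals, and uniform bounds for the jumping locus of an $F$-isocrystal are due to him and to Tsuzuki \cite{Ts}. The idea of improving a lattice along a destabilizing subbundle goes back to Langton \cite{La}. We apply it to the full de Rham bundle, using only modifications that come from isogenies. The connection then controls the differences of consecutive slopes, while Frobenius and Verschiebung control their ratios.

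Section 1 collects facts about slopes and conductors. Section 2 attaches an isogeny to a suitable subbundle of the de Rham bundle and computes its effect on the height. The main theorem is proved in Section 3, and the corollaries in Section 4.

\section{Slopes and Heights}

\subsection{Definitions and standard facts}

Let $Y$ be a smooth, projective, connected curve over $k$ with function field $L$. We do not assume that $Y$ is geometrically connected, and all degrees are taken over $k$. Let $\sigma$ be the absolute Frobenius of $Y$. It is flat, and $\deg\sigma^*E=p\deg E$. A \emph{subbundle} of a vector bundle is a subsheaf with locally free quotient. It is determined by its generic fibre.

\begin{definition}
Let $E$ be a vector bundle on $Y$, of slope $\mu(E)=\deg E/\operatorname{rank}E$, with Harder--Narasimhan filtration $0=E_0\subset E_1\subset\dots\subset E_r=E$. The \emph{slopes} of $E$ are the numbers $\mu_i=\mu(E_i/E_{i-1})$, so that $\mu_1>\dots>\mu_r$. The multiplicity of $\mu_i$ is the rank of $E_i/E_{i-1}$. We write $P(E)$ for the sum of the positive slopes, counted with multiplicity.
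\end{definition}

We will use the following properties without comment. Every nonzero locally free quotient of $E_i$ has slope at least $\mu_i$, and every nonzero subsheaf of $E/E_i$ has slope at most $\mu_{i+1}$. Every subsheaf of $E$ has degree at most $P(E)$. If $\deg E=0$, then $\deg E_i>0$ for $0<i<r$, and the negative slopes add up to $-P(E)$.

\begin{lemma}[Cartier descent, {\cite[Theorem 5.1]{Ka70}}]\label{cartier}
A subbundle of $\sigma^*E$ whose generic fibre is stable under the canonical connection has the form $\sigma^*E'$ for a subbundle $E'$ of $E$.
\end{lemma}

\begin{definition}
If $A$ is a semistable abelian variety over $L$ with N\'eron model $\CA$ over $Y$, put $h_Y(A)=-\deg\Lie(\CA)$. If $A$ is any abelian variety over $K$, its \emph{stable height} is $h(A)=h_Y(A_L)/[L:K]$, where $L/K$ is any finite extension over which $A$ is semistable.
\end{definition}

\begin{lemma}[{\cite[Chapitre XI]{MB85}}]\label{nonneg}
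The integer $h_Y(A)$ is non-negative.
\end{lemma}

\subsection{Passing to semistable reduction}

\begin{lemma}\label{conductor}
Let $A$ be an abelian variety over $K$, let $\ell\ne p$ be an odd prime, and let $L=K(A[\ell])$. Let $S\subset Y$ be the reduced preimage of the set of places of bad reduction of $A$. Then $A_L$ is semistable, $Y\to X$ is \'etale outside $S$, and
$$\deg\Omega^1_Y(S)\le[L:K]\,\chi(A).$$
\end{lemma}

\begin{proof}
Semistability is Raynaud's criterion \cite[Expos\'e IX, 4.7]{SGA7}, and $A[\ell]$ is unramified at the places of good reduction. Let $v$ be a bad place, and let $G_0\supset G_1\supset\cdots$ be the ramification groups of a place of $L$ above $v$. The exponent of the different is $d=\sum_{i\ge0}(|G_i|-1)$. By the Riemann--Hurwitz formula,
$$\frac{\deg\Omega^1_Y(S)}{[L:K]}=2\gamma-2+\sum_{v\text{ bad}}\delta_v\deg v,\qquad
\delta_v=\frac{d+1}{|G_0|}=1+\sum_{i\ge1}\frac{|G_i|-1}{|G_0|}.$$
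The exponent of $\ff_A$ at $v$ is
$$\codim (V_\ell A)^{I_v}+\sum_{i\ge1}\frac{|G_i|}{|G_0|}\codim A[\ell]^{G_i},$$
where $I_v$ is the inertia group. The first term is at least $1$ by the criterion of N\'eron--Ogg--Shafarevich. Since $G_i$ acts faithfully on $A[\ell]$, we have $\codim A[\ell]^{G_i}\ge1$ whenever $G_i\neq1$. So the exponent is at least $\delta_v$.
\end{proof}

\section{Dieudonn\'e Crystals}

In this section $Y$ and $L$ are as above, $S\subset Y$ is a reduced divisor, and $Y^\sharp$ is $Y$ with the logarithmic structure defined by $S$. Abelian varieties over $L$ are assumed to be semistable, with good reduction outside $S$. These conditions are preserved by isogenies.

\subsection{The de Rham bundle}

\begin{definition}
A \emph{Dieudonn\'e crystal} is a finite locally free crystal $D$ over $\ZZ_p$, together with morphisms $F:\sigma^*D\to D$ and $V:D\to\sigma^*D$ such that $FV=p$ and $VF=p$.
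\end{definition}

We use covariant Dieudonn\'e theory. Thus the crystal of an abelian scheme or $p$-divisible group is the one that \cite{BBM} attaches to its dual. We need the following two theorems.

\begin{theorem}[Kato--Trihan, {\cite[\S4 and 5.1--5.4]{KT}}]\label{kt}
The Dieudonn\'e crystal of $A$ on $Y-S$ extends, functorially in $A$, to a Dieudonn\'e crystal $D(A)$ of rank $2g$ on $Y^\sharp$. Its value $H$ on $Y$ has a canonical surjection $H\to\Lie(\CA)$, which extends the one given by the Hodge filtration on $Y-S$.
\end{theorem}

\begin{theorem}[de Jong, {\cite[Main Theorem 1]{dJ}}]\label{dejong}
The Dieudonn\'e functor is an equivalence from $p$-divisible groups over $L$ to Dieudonn\'e crystals over $\Spec L$.
\end{theorem}

A Dieudonn\'e crystal over $\Spec L$ amounts to a finite free module $M$ over a Cohen ring of $L$, with a topologically quasi-nilpotent connection and horizontal maps $F$ and $V$ as above \cite[\S2]{dJ}. For the module $M$ of $A$ we have $M/pM=H_L$.

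\begin{definition}
We call $H$ the \emph{de Rham bundle} of $A$, and we put $\Fil=\ker(H\to\Lie(\CA))$.
\end{definition}

The bundle $H$ carries a connection $\nabla:H\to H\otimes\Omega^1_Y(S)$. It also carries maps $F:\sigma^*H\to H$ and $V:H\to\sigma^*H$, which are horizontal for the canonical connection on $\sigma^*H$. On $Y-S$, the kernel of $F$ is $\sigma^*\Fil$ \cite[4.3.10]{BBM}.

Fix a smooth formal lift $\CY$ of $Y$ over the Witt vectors of $k$, together with a lift of $S$. A finite locally free crystal on $Y^\sharp$ evaluates to a vector bundle on $\CY$. We write $\CD$ and $\CD^\sigma$ for the values of $D(A)$ and $\sigma^*D(A)$. They reduce modulo $p$ to $H$ and $\sigma^*H$.

\begin{lemma}\label{degrees}
The maps $F$ and $V$ induce an exact sequence
$$0\to\sigma^*(H/\Fil)\xrightarrow{\ F\ }H\xrightarrow{\ V\ }\sigma^*\Fil\to0.$$
Moreover $\deg H=0$, $\deg\Fil=h_Y(A)$, and $\coker(F:\CD^\sigma\to\CD)$ is a vector bundle on $Y$ of degree $p\,h_Y(A)$.
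\end{lemma}

\begin{proof}
On $\CY$ the maps $F$ and $V$ are injective. If $Fx=py=FVy$, then $x=Vy$. Hence $\ker F=\im V$ modulo $p$, and in the same way $\ker V=\im F$. The kernel of $F$ is a subbundle of $\sigma^*H$ which agrees generically with $\sigma^*\Fil$, so the two are equal. This gives the exact sequence.

Taking degrees, we find $\deg H=p\deg H$. Thus $\deg H=0$ and $\deg\Fil=-\deg\Lie(\CA)$. Finally, $\CD/F\CD^\sigma$ is killed by $p$, so it equals $H/F\sigma^*H\cong\sigma^*\Fil$.
\end{proof}

\subsection{Isogenies from subbundles}

\begin{definition}
A subbundle $W\subset H$ is \emph{horizontal} if $\nabla W\subset W\otimes\Omega^1_Y(S)$. It is \emph{admissible} if, in addition, $F(\sigma^*W)\subset W$ and $V(W)\subset\sigma^*W$. Each of these conditions can be checked at the generic point.
\end{definition}

\begin{theorem}\label{isogeny}
To each admissible subbundle $W\subset H$ is canonically attached a subgroup scheme $N_W\subset A[p]$ over $L$, and
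$$h_Y(A/N_W)=h_Y(A)-\frac{p-1}{p}\deg W.$$
\end{theorem}

\begin{proof}
Let $M$ be the Dieudonn\'e module of $G=A[p^\infty]$, and let $M'\subset M$ be the preimage of $W_L$. Since $W$ is admissible, $M'$ is stable under $\nabla$, $F$ and $V$. By Theorem \ref{dejong}, the maps $M\xrightarrow{p}M'\subset M$ come from homomorphisms of $p$-divisible groups $G\to G'\to G$. Their composite in either order is $p$, so they are isogenies. Let $N_W$ be the kernel of $G\to G'$, and put $A'=A/N_W$. Then $A'[p^\infty]=G'$, and multiplication by $p$ on $A$ factors as $A\to A'\xrightarrow{\varphi}A$.

Let $\CD'$ and $\CD'^\sigma$ be the bundles on $\CY$ attached to $A'$. The isogeny $\varphi$ induces injections $\CD'\to\CD$ and $\CD'^\sigma\to\CD^\sigma$ whose cokernels are killed by $p$. Put $Q=\CD/\CD'$. The local rings of $\CY$ at closed points are regular of dimension two, and $Q$ has projective dimension at most one over them. By the Auslander--Buchsbaum formula, $Q$ has no section supported at a closed point. It is therefore a locally free quotient of $H$. Its generic fibre is $M/M'$, so $Q=H/W$. The second cokernel can also be computed modulo $p$, and so it is $\sigma^*Q$.

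Frobenius maps the exact sequence $0\to\CD'^\sigma\to\CD^\sigma\to\sigma^*Q\to0$ to the exact sequence $0\to\CD'\to\CD\to Q\to0$. Write $F_Q:\sigma^*Q\to Q$ for the induced map. The snake lemma gives an exact sequence of coherent sheaves on $Y$,
$$0\to\ker F_Q\to\CD'/F\CD'^\sigma\to\CD/F\CD^\sigma\to\coker F_Q\to0.$$
Taking degrees and using Lemma \ref{degrees}, we get
$$p\,h_Y(A)-p\,h_Y(A')=\deg\coker F_Q-\deg\ker F_Q=\deg Q-\deg\sigma^*Q=(p-1)\deg W,$$
because $\deg Q=-\deg W$.
\end{proof}

\section{The Height Bound}

For the rest of the paper, $A$ is an arbitrary abelian variety of dimension $g\ge1$ over $K$. We take $L$, $Y$ and $S$ from Lemma \ref{conductor}, and we put
$$\Gamma=\Gal(L/K),\qquad \chi_Y=\max(0,\ \deg\Omega^1_Y(S))\le[L:K]\,\chi(A).$$
Among the quotients of $A$ by finite $K$-subgroup schemes of $p$-power order, choose one of least height and call it $B$. This is possible by Lemma \ref{nonneg}. From now on $H$ is the de Rham bundle of $B_L$.

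\begin{theorem}\label{main}
We have $h_Y(B_L)\le P(H)\le c(p,g)\chi_Y$, and consequently
$$h(B)\le c(p,g)\,\chi(A).$$
If $g=2$, then $h(B)\le2\chi(A)$.
\end{theorem}

The inequality $h_Y(B_L)\le P(H)$ holds because $\Fil$ is a subbundle of $H$ of degree $h_Y(B_L)$. It remains to bound the slopes of $H$.

\subsection{Gaps between slopes}

Since $B$ is defined over $K$, the group $\Gamma$ acts on $H$, compatibly with its action on $Y$. This action preserves $\Fil$ and the Harder--Narasimhan filtration $0=H_0\subset\dots\subset H_r=H$. Let $\mu_1>\dots>\mu_r$ be the slopes of $H$.

\begin{lemma}\label{minimal}
No admissible $\Gamma$-invariant subbundle of $H$ has positive degree. In particular, $H_i$ is not admissible for $0<i<r$.
\end{lemma}

\begin{proof}
Let $W$ be admissible and $\Gamma$-invariant. The construction of $N_W$ is canonical, so $N_W$ is $\Gamma$-invariant and descends to a subgroup scheme $N\subset B[p]$ over $K$. If $\deg W>0$, then $h(B/N)<h(B)$ by Theorem \ref{isogeny}, contrary to the choice of $B$.
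\end{proof}

\begin{lemma}\label{gap}
Let $0<i<r$, and suppose that $\mu_i-\mu_{i+1}>\chi_Y$. Then $H_i$ is horizontal, and one of the following holds.
\begin{enumerate}
\item $0<\mu_{i+1}<\mu_i\le p\,\mu_{i+1}$.
\item $0>\mu_i>\mu_{i+1}\ge p\,\mu_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W=H_i$. The connection induces an $\mathcal O_Y$-linear map $W\to(H/W)\otimes\Omega^1_Y(S)$. The slopes of the source are at least $\mu_i$, and those of the target are at most $\mu_{i+1}+\chi_Y$. So the map is zero, and $W$ is horizontal. By Lemma \ref{minimal}, one of the two horizontal maps
$$V:W\to\sigma^*(H/W),\qquad F:\sigma^*W\to H/W$$
is nonzero.

Suppose that the first is nonzero, with image $I$. By Lemma \ref{cartier}, the saturation of $I$ is $\sigma^*E$ for a subbundle $E\subset H/W$. Therefore
$$\mu_i\le\mu(I)\le p\,\mu(E)\le p\,\mu_{i+1}.$$
Together with $\mu_i>\mu_{i+1}$, this forces $\mu_{i+1}>0$, and (1) holds.

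Suppose that the second is nonzero. By Lemma \ref{cartier}, its kernel is $\sigma^*W'$ for a subbundle $W'\subsetneq W$. Then $\sigma^*(W/W')$ is a subsheaf of $H/W$, and
$$p\,\mu_i\le p\,\mu(W/W')\le\mu_{i+1}.$$
This forces $\mu_i<0$, and (2) holds.
\end{proof}

\subsection{The proof for arbitrary $g$}

If $H$ is semistable, then $P(H)=0$ and there is nothing to prove. Otherwise $H$ has slopes of both signs. Counting with multiplicity, let
$$0<a_1\le\dots\le a_u\qquad\text{and}\qquad 0<b_1\le\dots\le b_w$$
be the positive slopes and the absolute values of the negative slopes. Then $u+w\le2g$ and $P(H)=\sum a_j=\sum b_j$. By Lemma \ref{gap},
\begin{equation}\label{recursion}
a_{j+1}\le\max(a_j+\chi_Y,\ p\,a_j),\qquad b_{j+1}\le\max(b_j+\chi_Y,\ p\,b_j).
\end{equation}
In both cases of Lemma \ref{gap}, the two slopes are nonzero and have the same sign. Hence two consecutive slopes differ by at most $\chi_Y$ if one of them is zero or if their signs are opposite. It follows that
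\begin{equation}\label{start}
a_1\le\chi_Y,\qquad b_1\le\chi_Y,\qquad\text{and}\qquad a_1+b_1\le\chi_Y\ \text{ if }u+w=2g.
\end{equation}

Define $t_1=\frac12$ and $t_{j+1}=\max(t_j+1,\ p\,t_j)$. For odd $p$ we have $t_j=\frac12p^{j-1}$. For $p=2$ we have $t_j=3\cdot2^{j-3}$ when $j\ge2$. In both cases $t_1+\dots+t_g=c(p,g)$.

The conditions \eqref{recursion} and \eqref{start} are symmetric in the two sequences, so there are only two cases to consider.

\begin{itemize}
\item Suppose that $u=w=g$. By \eqref{start} we may assume that $a_1\le t_1\chi_Y$. Then \eqref{recursion} gives $a_j\le t_j\chi_Y$ for all $j$, and $P(H)\le c(p,g)\chi_Y$.
\item Otherwise we may assume that $u\le g-1$. Since $a_1\le\chi_Y\le t_2\chi_Y$, we get $a_j\le t_{j+1}\chi_Y$ for all $j$. Thus $P(H)\le(t_2+\dots+t_g)\chi_Y\le c(p,g)\chi_Y$.
\end{itemize}

Dividing by $[L:K]$ gives $h(B)\le c(p,g)\chi(A)$. \qed

\subsection{The proof for abelian surfaces}

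For surfaces, the $p$-curvature rules out both cases of Lemma \ref{gap}. Fix a nonzero derivation $\partial$ of $L$. Let $\theta:\Fil_L\to(H/\Fil)_L$ be the Kodaira--Spencer map induced by $\nabla(\partial)$, and let $\psi=\nabla(\partial)^p-\nabla(\partial^p)$ be the $p$-curvature. The space $H_L$ is the first de Rham cohomology of the dual of $B_L$, so Katz's formula takes the following form.

\begin{theorem}[{\cite[Theorem 3.2]{Ka72}}]\label{katz}
Up to sign, $\psi$ is the composite
$$H_L\xrightarrow{\ V\ }\sigma^*\Fil_L\xrightarrow{\ \sigma^*\theta\ }\sigma^*(H/\Fil)_L\xrightarrow{\ F\ }H_L.$$
\end{theorem}

By Lemma \ref{degrees}, the first map is surjective, the last is injective, and $\psi^2=0$. Since $\psi$ preserves horizontal subspaces, it vanishes on any horizontal subspace or quotient of dimension one.

Now let $g=2$. We may assume that $h(B)>0$. Then $\theta\ne0$, since otherwise $\Fil$ would be admissible, contrary to Lemma \ref{minimal}. If $u=1$ or $w=1$, then $P(H)\le\chi_Y$ by \eqref{start}. So assume that $u=w=2$. We claim that
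\begin{equation}\label{surface}
a_2\le a_1+\chi_Y\qquad\text{and}\qquad b_2\le b_1+\chi_Y.
\end{equation}

Suppose that $a_2>a_1+\chi_Y$. Then $W=H_1$ is a horizontal line subbundle of degree $a_2$. The degree $p\,a_2$ of $\sigma^*W$ exceeds every slope of $H$, so $F(\sigma^*W)=0$ and $W\subset\Fil$. As $W$ is horizontal, $W_L\subset\ker\theta$. Since $\theta\ne0$ and $\Fil$ has rank two, $W_L=\ker\theta$. From $\psi(W_L)=0$ and Theorem \ref{katz} we get
$$V(W_L)\subset\sigma^*\ker\theta=\sigma^*W_L.$$
Thus $W$ is admissible, contrary to Lemma \ref{minimal}.

Suppose that $b_2>b_1+\chi_Y$. Then $W=H_{r-1}$ is horizontal of rank three, and $H/W$ has degree $-b_2$. The degree of $\sigma^*(H/W)$ is less than every slope of $H$, so $V(H)\subset\sigma^*W$ and $\Fil\subset W$. As $W$ is horizontal and $\theta\neq0$, the image of $\theta$ is the line $(W/\Fil)_L$. Since $\psi$ vanishes on $(H/W)_L$, Theorem \ref{katz} gives
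$$F(\sigma^*W_L)=\im\psi\subset W_L.$$
Again $W$ is admissible, which is impossible. This proves \eqref{surface}.

Combining \eqref{start} and \eqref{surface}, we obtain
$$2P(H)=a_1+a_2+b_1+b_2\le2(a_1+b_1)+2\chi_Y\le4\chi_Y.$$
Hence $h(B)\le2\chi(A)$, and the proof of Theorem \ref{main} is complete. \qed

\section{Jumps of the Newton Polygon}

We keep the notation of Section 3. The varieties $A$ and $B$ have the same places of good reduction, and the same Newton polygons at those places. The cover $Y\to X$ is \'etale there. So a set of such places of total degree $d$ has a reduced preimage of degree $[L:K]\,d$.

\begin{corollary}\label{ordinary}
If $A$ is ordinary, its places of good non-ordinary reduction have total degree at most
$$(p-1)h(B)\le(p-1)c(p,g)\chi(A).$$
If $g=2$, their total degree is at most $2(p-1)\chi(A)$.
\end{corollary}

\begin{proof}
The determinant of $V:\Fil\to\sigma^*\Fil$ is the Hasse invariant. It is a nonzero section of a line bundle of degree $(p-1)h_Y(B_L)$, and it vanishes at every point of good non-ordinary reduction. Now apply Theorem \ref{main}.
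\end{proof}

For other Newton polygons we use Katz's slope estimate.

\begin{lemma}[{\cite[1.4.3]{Ka79}}]\label{slopeestimate}
Let $(M,F)$ be an $F$-crystal of rank at most $R$ over a perfect field, all of whose Newton slopes are at least $\lambda$. Then $F^{n+R-1}$ is divisible by $p^{\lceil n\lambda\rceil}$ for every $n\ge1$.
\end{lemma}

\begin{corollary}\label{newton}
There is a constant $C(p,g)$, depending only on $p$ and $g$, such that the places of good reduction at which the Newton polygon of $A$ differs from the generic one have total degree at most $C(p,g)(1+\chi(A))$.
\end{corollary}

\begin{proof}
For $1\le i\le2g$, let $\nu_i$ be the ordinate of the generic Newton polygon at $i$, and let $\nu_i(y)$ be the corresponding ordinate at a point $y\in Y-S$. These numbers are the least Newton slopes of the $i$-th exterior powers of the crystals. They lie in $[0,g]$ and have denominators at most $2g$. Let $Z_i$ be the set of $y$ with $\nu_i(y)\ge\nu_i+1/(4g^2)$. By Grothendieck's specialization theorem \cite[2.3.1]{Ka79}, every point at which the polygon jumps lies in some $Z_i$.

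Put $R=4^g$, $n=4g^3R$ and $m=n+R-1$. Let $\Phi$ be the value on $\CY$ of the morphism
$$\textstyle\bigwedge^iF^m:(\sigma^m)^*\bigwedge^iD(B_L)\to\bigwedge^iD(B_L),$$
and let $p^e$ be the largest power of $p$ that divides $\Phi$. Looking at the generic point, we see that $e\le m\nu_i$. For $y\in Z_i$ we have
$$n\nu_i(y)\ge n\nu_i+gR>m\nu_i\ge e.$$
By Lemma \ref{slopeestimate}, the restriction of $\Phi$ to an unramified lift of $y$ is divisible by $p^{e+1}$. Hence $p^{-e}\Phi$ reduces to a nonzero map
$$\textstyle\overline\Phi:(\sigma^m)^*\bigwedge^iH\to\bigwedge^iH$$
which vanishes on $Z_i$.

Put $b=\lceil(c(p,g)+1)\chi(A)\rceil+2$. Since $k$ is finite, $X$ has a line bundle of degree $b$. Let $\mathcal M$ be its pullback to $Y$. By Theorem \ref{main}, all slopes of $H\otimes\mathcal M$ and of $H^\vee\otimes\mathcal M$ are at least
$$[L:K](\chi(A)+2)>\deg\Omega^1_Y+[L:K].$$
So on each geometric component of $Y$, of genus $\gamma'$ say, their slopes exceed $2\gamma'-1$. Both bundles are therefore generated by global sections. The same is then true of
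$$\textstyle(\sigma^m)^*\bigwedge^iH\otimes\mathcal M^{ip^m}\qquad\text{and}\qquad\bigwedge^iH^\vee\otimes\mathcal M^i.$$
Pairing suitable sections of these two bundles through $\overline\Phi$ gives a nonzero section of $\mathcal M^{i(p^m+1)}$ that vanishes on $Z_i$. Thus $\deg Z_i\le i(p^m+1)\,b\,[L:K]$. Summing over $i$ and dividing by $[L:K]$ proves the corollary.
\end{proof}

We end with two examples. The first shows that Theorem \ref{main} and Corollary \ref{ordinary} are sharp for $g=1$. The second shows that the isogeny in Theorem \ref{main} cannot be omitted.

\begin{example}\label{modular}
Let $N\ge5$ be prime to $p$, and let $E$ be the generic fibre of the universal curve over $X_1(N)$. It is semistable, with bad reduction exactly at the cusps, and the Kodaira--Spencer isomorphism gives $h(E)=\frac12\chi(E)$. The Hasse invariant has simple zeros, so the supersingular places have total degree $\frac12(p-1)\chi(E)$ (see \cite[10.13.11 and 12.4.3]{KM}). The proof of Corollary \ref{ordinary} then shows that every elliptic curve isogenous to $E$ has height at least $\frac12\chi(E)$.
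\end{example}

\begin{example}\label{needisogeny}
With $E$ as above, let $A_n=E\times E^{(p^n)}$. The conductor of $A_n$ does not depend on $n$. Its Kodaira--Spencer map is nonzero, so $A_n$ is not a Frobenius twist. Nevertheless $h(A_n)=(1+p^n)h(E)$ tends to infinity with $n$.
\end{example}

\end{document}
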